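\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{pf}[1][Proof.]{\noindent{\bf #1}\enspace}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\title{\Large\bf A Converse of the Bahri--Coron Theorem\\ on Three Dimensional Thin Plates and Shells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\noindent{\bf ABSTRACT.-}
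We study the problem $(P_\e)$: $-\Delta u=u^5$, $u>0$ in $\Omega_\e$, $u=0$ on $\partial\Omega_\e$, where $\Omega_\e\subset\R^3$ is a thin neighborhood of a compact curve or surface $M$. If $M$ is a curve, a planar domain, or any surface of nonpositive curvature, we prove that for small $\e$ the problem is solvable if and only if $M$ is not contractible. We also prove that there is no solution when $M$ is an orientable surface with strictly convex boundary and no closed geodesic. No bound on the energy is assumed. The main tool is a one-sided inequality for the stress tensor of a positive solution, which we obtain from an electrical network on a random tree.}

\section{Introduction}

Let $\Omega$ be a smooth bounded domain of $\R^3$. This paper is about the solvability of
$$
(P_\Omega)\qquad -\Delta u=u^5,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
$$
Pohozaev \cite{P} excluded solutions in starshaped domains. Bahri and Coron \cite{BC} produced a solution whenever $H_j(\Omega;\mathbb Z_2)\neq0$ for some $j\geq1$. The converse of their theorem, a question raised by Brezis \cite{Br}, fails in general: see Dancer \cite{Da1}, Ding \cite{Di} and Passaseo \cite{Pa}. Deciding which contractible domains carry a solution has been an open problem since then.

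Much less is known about nonexistence than about existence. In higher dimensions, solutions below a prescribed energy level were excluded in certain nonstarshaped domains by Carpio Rodr\'iguez, Comte and Lewandowski \cite{CCL}, and in thin annuli by Ben Ayed, El Mehdi and Hammami \cite{BEH}. Dancer \cite{Da2} treated nearly starshaped domains, and showed that a domain without solutions need not be conformal to a starshaped one. The work closest to ours is that of Molle and Passaseo \cite{MP} on tubular domains. They prove nonexistence in thin tubes around an arc when the growth is strictly supercritical. Their theorem for tubes around a manifold of dimension $k\geq2$ in $\R^n$ requires $n>k+2$, so it does not apply in $\R^3$.

Here we solve the problem for thin neighborhoods of curves and of nonpositively curved surfaces. Let $M\subset\R^3$ be a smooth compact connected submanifold of dimension $k\in\{1,2\}$, possibly with boundary. Let $\varrho$ be the intrinsic distance to $\partial M$, with $\varrho=\infty$ if $\partial M=\emptyset$. Fix a smooth nondecreasing function $\varpi$ on $[0,\infty)$ with $\varpi(0)=0$, $\varpi'(0)>0$ and $\varpi=1$ on $[1,\infty)$, and put
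$$
\Omega_\e=\big\{y+z:\ y\in M,\ z\perp T_yM,\ |z|^2<\e^2\varpi(\varrho(y)/\e)\big\}.
$$
This is the tube of radius $\e$ around $M$, with a rounded rim. For small $\e$ it is a smooth domain, homotopy equivalent to $M$. We write $(P_\e)$ for $(P_{\Omega_\e})$.

\begin{thm}\label{t:1}
Let $M$ be a curve, or a surface of nonpositive Gauss curvature. There is $\e_0>0$ such that, for $\e<\e_0$, $(P_\e)$ has a solution if and only if $M$ is not contractible.
\end{thm}

In particular, a thin plate over a smooth planar domain of any shape carries a solution exactly when the planar domain has a hole. The existence part is the theorem of Bahri and Coron. The nonexistence part comes from a more general criterion. Call a smooth tangent vector field $X$ on $M$ \emph{expanding} if $\langle\nabla_\tau X,\tau\rangle>0$ for every tangent vector $\tau\neq0$, and $X$ points strictly outward along $\partial M$.

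\begin{thm}\label{t:2}
If $M$ carries an expanding vector field, then $(P_\e)$ has no solution for small $\e$.
\end{thm}

\begin{cor}\label{c:1}
Let $M$ be an orientable surface with nonempty, strictly geodesically convex boundary. If $(P_\e)$ is solvable along a sequence $\e\to0$, then $M$ contains a closed geodesic.
\end{cor}

Some geometric assumption is necessary. Tubes around sufficiently large spherical caps are contractible and carry solutions however thin they are \cite[Section 3]{MP}. Such caps contain a great circle. We do not prove the converse of Corollary \ref{c:1}, and the problem for arbitrary contractible domains remains open.

The proof rests on the Pohozaev identity, and has to overcome two difficulties. First, at the critical exponent the identity has no interior term of good sign. Errors must be compared with the boundary term, which is arbitrarily small relative to the energy when $u$ concentrates. Second, on a surface an expanding field is in general far from conformal, and this creates an interior term of leading order.

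Both difficulties are resolved by Proposition \ref{p:tree}. It says that, on average, a positive solution is under tension in every direction along which the domain is invariant. It plays a role similar to that of Modica's inequality \cite{Mo} for the Allen--Cahn equation. Its proof combines classical ideas: branching representations of polynomial equations \cite{Mc}, Markov fields on trees built from fixed points \cite{Z}, the Cram\'er--Rao inequality, and the mass transport form of Foster's theorem on effective resistances \cite{AL,BLPS,LP}. It uses that $u$ is positive and that the exponent $5$ is an integer.

Section 2 fixes the notation. Section 3 contains the local estimates for positive solutions, and Section 4 the proofs of the results above. Proposition \ref{p:tree} and the construction of expanding fields are in the Appendix.

\section{Notation}

We work in the dilated sets $D=\e^{-1}\Omega_\e$ and $\Gamma=\e^{-1}M$. The function $u$ is always a solution of $(P_D)$. We write $d=\dist(\cdot,\partial D)$, $\nu$ for the outer normal, and $G_D$ for the Green function. The constants $c,C>0$ do not depend on $u$ or on small $\e$. Dependence on further parameters is shown by subscripts.

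The domains $D$ have uniformly bounded geometry. They satisfy interior and exterior ball conditions with a fixed radius $2r_0\leq1/2$, and their boundaries are uniformly smooth. Two points at distance at most $L$ are joined in $D$ by a path of length at most $C_L$.

For $x\in\overline D$ and $E\subset\R^3$ we set
$$
h(x)=\inf_{D\cap B(x,1)}\frac ud>0,\qquad \cH(E)=\int_{D\cap E}h^2,\qquad S=\nabla u\otimes\nabla u-\frac13u^6I .
$$
Note that
\begin{equation}\label{trace}
\tr S=\tfrac12\Delta(u^2).
\end{equation}
For smooth $\zeta$ and for $F\geq0$ we put
$$
[\zeta]=\|\nabla\zeta\|_\infty+\|D^2\zeta\|_\infty,\qquad \cK(F)=\iint F(x)F(y)e^{-|x-y|/2}\,dx\,dy .
$$

We use three model kernels, indexed by $j\in\{1,2,3\}$. Write $x=(x',x'')\in\R^j\times\R^{3-j}$.
\begin{itemize}
\item If $j\leq2$, then $\cC=\{|x''|<a\}$ with $a\in[1/2,1]$, and $p_t$ is the Dirichlet heat kernel of $\cC$.
\item If $j=3$, then $\cC=\R^3$, and $p_t$ is the heat kernel of $-\Delta+m^2$ with $m\geq1$.
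\end{itemize}
In each case $p_t(x,y)=(4\pi t)^{-j/2}e^{-|x'-y'|^2/4t}q_t(x'',y'')$, where $q_t$ is a symmetric semigroup. We denote by $G$ both the kernel $\int_0^\infty p_t\,dt$ and the associated operator. Since $p_t\leq Ct^{-3/2}e^{-t}e^{-|x-y|^2/4t}$, we have
\begin{equation}\label{ker}
\int_0^\infty\big(t+|x-y|\big)\Big(1+\frac{|x-y|^2}{t}\Big)^2p_t(x,y)\,dt\leq Ce^{-|x-y|/2}.
\end{equation}

\section{Local behavior of positive solutions}

The aim of this section is to compare $S$ with $h^2$. The point is that the energy of $u$ does not appear in the bounds.

\begin{thm}\label{t:3}
{\rm(i)} For every $\zeta\in C_c^\infty(\R^3)$,
$$
\Big|\int_D\zeta S\Big|\leq C\|\zeta\|_{C^2}\,\cH\big(\{\dist(\cdot,\supp\zeta)<3\}\big).
$$
{\rm(ii)} Let $\eta>0$. For every sufficiently large $L$ there are $\Lambda\geq20L$ and $\e_1>0$ with the following property. Let $\e<\e_1$, and let $y\in\Gamma$ satisfy $\dist(y,\partial\Gamma)\geq\Lambda$. Take orthonormal coordinates $(x',x'')$ centered at $y$ with $T_y\Gamma=\R^k\times\{0\}$. If $\zeta=\zeta(x')$ is smooth and supported in $\{|x'|<L\}$, with $0\leq\zeta\leq1$ and $[\zeta]\leq L^{-1/2}$, then for every unit vector $e\in T_y\Gamma$,
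$$
\int_{D\cap B(y,10L)}\zeta\,S(e,e)\leq\eta\,\cH(B(y,10L)).
$$
\end{thm}

We begin with estimates that come from positivity. The boundary argument is a form of that of de Figueiredo, Lions and Nussbaum \cite{FLN}.

\begin{lem}\label{l:loc}
There is $\delta>0$ such that, for $x,\tilde x\in\overline D$:
\begin{itemize}
\item[\rm(a)] $h(x)\leq C$, and $h(x)\leq C_Lh(\tilde x)$ if $|x-\tilde x|\leq L$;
\item[\rm(b)] $\int_{D\cap B(x,1)}u^5\leq Ch(x)$ and $\int_{D\cap B(x,1)}u^2\leq Ch(x)^2$;
\item[\rm(c)] $|D^iu(x)|\leq Ch(x)$ for $0\leq i\leq4$ if $d(x)\leq\delta$, and $|\nabla u|\geq h$ on $\partial D$.
\end{itemize}
\end{lem}

\begin{pf}
The function $u$ is positive and superharmonic. In dimension three the weak Harnack inequality \cite[Theorem 8.18]{GT} holds with exponent $2$. Apply it along a chain of balls, and then use the Hopf barrier in the interior tangent balls. This gives
\begin{equation}\label{wh}
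\|u\|_{L^2(B(x,r/2))}\leq C_{r,L}\,h(\tilde x)\qquad\text{if }d(x)\geq r,\ |x-\tilde x|\leq L .
\end{equation}
The second part of (a) follows. Testing the equation with a cutoff gives
\begin{equation}\label{mass}
\int_{B(x,r/4)}u^5\leq C_rh(x)\qquad\text{if }d(x)\geq r .
\end{equation}
Since $u\geq c_rh(x)$ on this ball, $h(x)^5\leq C_rh(x)$. This completes (a).

Now let $x_0\notin\overline D$ with $s_0=\dist(x_0,D)\in[r_0/2,r_0]$. By the exterior ball condition, the cap $\Sigma_\lambda=D\cap B(x_0,\lambda)$ lies within $C\sqrt{\lambda-s_0}$ of the point of $\partial D$ nearest to $x_0$. Hence there is a fixed small $\delta_1>0$ such that, for $s_0<\lambda\leq s_0+\delta_1$, the inversion $x\mapsto x^\lambda$ in $\partial B(x_0,\lambda)$ maps $\overline D\cap B(x_0,\lambda)$ into $D$.

The Kelvin transform $u_\lambda(x)=\lambda|x-x_0|^{-1}u(x^\lambda)$ solves the same equation as $u$ in $\Sigma_\lambda$. It equals $u$ on the spherical part of $\partial\Sigma_\lambda$, and exceeds $u$ on the rest. The maximum principle in sets of small measure and the usual continuation in $\lambda$ \cite{BN} give $u\leq u_\lambda$ in $\Sigma_\lambda$ for all these $\lambda$. In particular $u(x)\leq2u(x^\lambda)$.

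Let $d(x)\leq2\delta$, where $\delta=\delta_1/8$, and let $\nu$ be the normal at the nearest boundary point. For $\tilde x\in B(x-\frac14\delta_1\nu,c\delta_1)$, with $c$ small, take
$$
x_0=x+\frac{3r_0}4\,\frac{x-\tilde x}{|x-\tilde x|},\qquad \lambda^2=|x-x_0|\,|\tilde x-x_0| .
$$
These values are admissible, and $x^\lambda=\tilde x$. So $u(x)\leq2u(\tilde x)$ for all $\tilde x$ in a ball of fixed radius and depth. By \eqref{wh}, $u(x)\leq Ch(x)\leq C$.

Thus in $\{d<2\delta\}$ the function $u$ solves a linear equation with bounded coefficient $u^4$. Elliptic regularity gives the upper bounds in (c), and the lower bound is immediate from the definition of $h$. Finally, (b) follows from (c), \eqref{wh} and \eqref{mass}.
\end{pf}

Split $\R^3$ into unit cubes, and use Lemma \ref{l:loc} and Young's convolution inequality. For $Q\subset D$ we obtain
\begin{equation}\label{KH}
\cK(u^51_Q)\leq C\,\cH\big(\{\dist(\cdot,Q)<3\}\big).
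\end{equation}

The next inequality concerns the model kernels of Section 2. It is proved in the Appendix.

\begin{pro}\label{p:tree}
Let $F\geq0$ be a bounded function on $\cC$ with bounded support. Let $\chi,\zeta\in C_c^\infty(\R^j)$, viewed as functions of $x'$, satisfy $0\leq\chi\leq1$ and $\zeta\geq0$. Assume that $(GF)^5\leq F$ in $\cC\cap\{\chi\neq0\}$, and set
$$
f=\chi^2F,\qquad U=Gf,\qquad g=f-\chi^2U^5\geq0 .
$$
Then, for every unit vector $e\in\R^j\times\{0\}$,
$$
\int_\cC\zeta\Big((\partial_eU)^2-\frac13fU\Big)\leq\frac16\int_\cC\zeta gU+C\big([\zeta]+\|\zeta\|_\infty[\chi]\big)\cK(F).
$$
\end{pro}

We apply it in the following way. Suppose that
\begin{equation}\label{hyp}
\cC\cap\{\chi\neq0\}\subset Q\subset\cC\cap D,\qquad G\leq G_D\ \text{ on }Q\times Q,\qquad \chi=1\ \text{ near }\supp\zeta .
\end{equation}
Take $F=u^51_Q$. Then $GF\leq G_Du^5=u$ in $Q$, so the proposition applies. The function $w=u-U$ satisfies $0\leq w\leq u$ in $Q$. On the support of $\zeta$ we have $f=u^5$ and $gU\leq5u^5w$. Moreover,
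$$
\int_\cC\zeta\big((\partial_eu)^2-(\partial_eU)^2\big)=-\int_\cC(u+U)\,\partial_e(\zeta\partial_ew).
$$
Therefore
\begin{equation}\label{cmp}
\int_\cC\zeta S(e,e)\leq\int_\cC\Big(2u\,|\partial_e(\zeta\partial_ew)|+\zeta u^5w\Big)+C\big([\zeta]+\|\zeta\|_\infty[\chi]\big)\cK(F).
\end{equation}

\begin{pf}[Proof of Theorem \ref{t:3}.]
(i) We use a partition of unity and write each piece as a difference of nonnegative functions. It is then enough to show that $|\int_D\zeta S|\leq Ch(x_0)^2$ when $\zeta\geq0$, $\|\zeta\|_{C^2}\leq1$ and $\supp\zeta\subset B(x_0,r_1)$. Here $x_0\in\overline D$, and $r_1\leq\delta/12$ is a fixed radius chosen below.

If $d(x_0)\leq\delta/2$, the bound follows from Lemma \ref{l:loc}(c). Otherwise, comparison with the Green function of $B(x_0,\delta/2)$ gives
$$
G_D(x,y)\geq\frac1{4\pi|x-y|}-C_1\qquad\text{for }x,y\in B(x_0,\delta/4).
$$
Take $j=3$, $m=\max(1,8\pi C_1)$ and $r_1\leq1/(6m)$. Then $G(x,y)=e^{-m|x-y|}/(4\pi|x-y|)$ is at most $G_D(x,y)$ on $Q\times Q$, where $Q=B(x_0,3r_1)$. Choose $\chi$ supported in $Q$ and equal to $1$ on $B(x_0,2r_1)$, so that \eqref{hyp} holds.

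In $B(x_0,2r_1)$ we have $-\Delta w=m^2U$ and $0\leq w,U\leq u$. By Lemma \ref{l:loc}(b), the $H^2$ and $L^\infty$ norms of $w$ on $B(x_0,r_1)$ are at most $Ch(x_0)$. Hence \eqref{cmp} gives
$$
\int\zeta S(e,e)\leq Ch(x_0)^2\qquad\text{for every unit vector }e\in\R^3 .
$$
By \eqref{trace}, the trace of the symmetric matrix $\int\zeta S$ equals $\frac12\int u^2\Delta\zeta=O(h(x_0)^2)$. So its eigenvalues are also bounded below by $-Ch(x_0)^2$.

(ii) Take $j=k$ and $a\in[1/2,1)$ with $2(1-a)\leq\delta$. Put $Q=\cC\cap\{|x'|<5L\}$ and $\cH_y=\cH(B(y,10L))$.

\emph{Step 1: the comparison of Green functions.} Let $a'=(1+a)/2$, and let $G'$ be the Green function of $\{|x''|<a'\}$. The difference $(G'-G)(\cdot,\tilde x)$ is the harmonic extension to $\cC$ of $G'(\cdot,\tilde x)|_{\partial\cC}$. Hence $G'-G\geq c_{a,L}>0$ on $Q\times Q$. By the maximum principle, the Green function of the truncated cylinder $\{|x'|<\Lambda/2,\ |x''|<a'\}$ differs from $G'$ on $Q\times Q$ by a quantity that tends to $0$ as $\Lambda\to\infty$. We may thus fix $\Lambda=\Lambda(a,L)\geq20L$ so that it dominates $G$ there.

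As $\e\to0$, the set $D\cap B(y,2\Lambda/3)$ converges smoothly to $\{|x''|<1\}\cap B(y,2\Lambda/3)$, uniformly in $y$. So for small $\e$ the truncated cylinder lies in $D$, and $d\leq2(1-a)$ on $(D\setminus\cC)\cap B(y,10L)$. Choose $\chi$ supported in $\{|x'|<5L\}$, equal to $1$ on $\{|x'|\leq4L\}$, with $[\chi]\leq C/L$. Then \eqref{hyp} holds.

By \eqref{KH}, the last term of \eqref{cmp} is at most $CL^{-1/2}\cH_y$. By Lemma \ref{l:loc}(c), the contribution of $D\setminus\cC$ to the integral in (ii) is at most $C(1-a)\cH_y$.

\emph{Step 2: the function $w$ is small.} It is harmonic in $Q\cap\{|x'|<4L\}$, and $0\leq w\leq u$. On the lateral boundary $|x''|=a$ we have $w=u\leq C(1-a)h$, with derivatives up to order four bounded by $Ch$. Write $h(x')=h(x',0)$ and $Z_{x'}=\cC\cap\{\tilde x:|\tilde x'-x'|<1\}$. Lemma \ref{l:loc} and elliptic estimates give
\begin{equation}\label{c3}
\|w\|_{C^3(Z_{x'})}\leq Ch(x')\qquad\text{for }|x'|\leq3L .
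\end{equation}
Let $\varphi>0$ be the first Dirichlet eigenfunction of $\{|x''|<a\}\subset\R^{3-k}$, with $\max\varphi=1$ and eigenvalue $\mu\geq2$. The average $\bar w(x')=\int w\varphi\,dx''$ satisfies $0\leq\bar w\leq Ch$ and
$$
-\Delta\bar w+\mu\bar w=-\int_{|x''|=a}w\,\partial_\nu\varphi\leq C(1-a)h\qquad\text{for }|x'|\leq3L .
$$
Multiply by $\psi^2\bar w$, where $\psi$ is a cutoff between the radii $2L$ and $3L$. This gives
\begin{equation}\label{wbar}
\int_{|x'|<2L}\bar w^2\leq C(1-a+L^{-2})\,\cH_y .
\end{equation}
The embedding of $C^3$ in $C^2$ is compact. Hence, for every $\sigma>0$,
\begin{equation}\label{ehr}
\|w\|_{C^2(Z_{x'})}\leq\sigma\|w\|_{C^3(Z_{x'})}+C_\sigma\int_{Z_{x'}}w\varphi ,
\end{equation}
and a dilation in $x''$ shows that $C_\sigma$ is independent of $a$.

\emph{Step 3: conclusion.} By Lemma \ref{l:loc}(b), the first integral on the right of \eqref{cmp}, restricted to $Z_{x'}$, is at most $Ch(x')\|w\|_{C^2(Z_{x'})}$. Sum over a covering of $\supp\zeta$ with bounded overlap, and use \eqref{c3}--\eqref{ehr} and the Cauchy--Schwarz inequality. Together with Step 1, this gives
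$$
\int_{D\cap B(y,10L)}\zeta S(e,e)\leq C\Big(\sigma+C_\sigma(1-a+L^{-2})^{1/2}+(1-a)+L^{-1/2}\Big)\cH_y .
$$
We choose $\sigma$ first, then $a$ close to $1$, and then $L$ large.
\end{pf}

\section{Proof of Theorems \ref{t:1} and \ref{t:2}}

For a smooth vector field $Y$, the Pohozaev identity reads
$$
\int_D\Big(DY(\nabla u,\nabla u)-\Big(\frac12|\nabla u|^2-\frac16u^6\Big)\dv Y\Big)=\frac12\int_{\partial D}|\nabla u|^2\,Y\cdot\nu .
$$
Using \eqref{trace}, we rewrite it as
\begin{equation}\label{poh}
\frac12\int_{\partial D}|\nabla u|^2\,Y\cdot\nu=\int_DS:DY-\frac14\int_Du^2\,\Delta\dv Y .
\end{equation}

\begin{pf}[Proof of Theorem \ref{t:2}.]
Let $X$ be expanding. After multiplying it by a constant, we may assume that $\langle\nabla_\tau X,\tau\rangle\geq|\tau|^2$. Extend $M$ and $X$ smoothly a little beyond $\partial M$.

For $z\perp T_yM$, let $\mathsf B_z$ be the shape operator, so that $\langle\mathsf B_z\tau,\tau'\rangle=\langle\mathrm{II}(\tau,\tau'),z\rangle$. Define
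$$
Y_0(y+z)=X(y)-\mathsf B_zX(y)+z,\qquad Y(x)=\e^{-1}Y_0(\e x).
$$
For curves, this is the field used in \cite{MP}. Suppose that $u$ solves $(P_D)$. We estimate the two sides of \eqref{poh}.

\emph{The boundary term.} The differential of the projection $y+z\mapsto y$ sends $Y_0(y+z)$ to $X(y)$. Also $d\varrho(X)\leq-c$ near $\partial M$. So the defining function $\Psi=|z|^2-\e^2\varpi(\varrho/\e)$ satisfies, on $\partial\Omega_\e$,
$$
Y_0\cdot\nabla\Psi=2|z|^2-\e\varpi'\,d\varrho(X)\geq2\e^2\varpi+c\,\e\varpi',\qquad|\nabla\Psi|\leq C\e .
$$
Hence $Y\cdot\nu\geq c(\varpi+\varpi'/\e)$ on $\partial D$. This is at least $c$ everywhere. Since $\varpi'(0)>0$, it is at least $c/\e$ on a band of fixed width along $\partial\Gamma$. Let $E_\Lambda=\{\dist(\cdot,\partial\Gamma)<2\Lambda\}$. Lemma \ref{l:loc}(a) and (c) give
\begin{equation}\label{low}
\frac12\int_{\partial D}|\nabla u|^2\,Y\cdot\nu\geq c_0\cH(D)+\frac{c_\Lambda}\e\,\cH(E_\Lambda),
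\end{equation}
with $c_0$ independent of $\Lambda$.

\emph{The interior term.} Let $A=\frac12(DY_0+DY_0^T)-I$. At a point $y\in M$ we have
$$
D_\tau Y_0=\nabla_\tau X+\mathrm{II}(\tau,X),\qquad D_zY_0=z-\mathsf B_zX .
$$
The mixed terms cancel in the symmetric part. So $A(y)$ vanishes on the normal space and is nonnegative on $T_yM$, that is,
\begin{equation}\label{A}
A(y)=\sum_{l=1}^k\alpha_l\,e_l\otimes e_l,\qquad e_l\in T_yM,\quad|e_l|=1,\quad0\leq\alpha_l\leq C .
\end{equation}
We have $\int_D\tr S=0$ and $|\Delta\dv Y|\leq C\e^2$. Hence the right side of \eqref{poh} is at most
$$
\int_DS:A(\e x)\,dx+C\e^2\cH(D).
$$

Fix $\eta>0$, and take $L,\Lambda$ as in Theorem \ref{t:3}(ii). Let $(\omega_i)$ be a partition of unity of $\R^3$ subordinate to a lattice of overlapping cubes of side $L/2$, with $[\omega_i]\leq C/L$. For each $i$ such that $\supp\omega_i$ meets $D$, choose $y_i\in\Gamma$ with $\supp\omega_i\subset B(y_i,L)$. The balls $B(y_i,10L)$ have bounded overlap, independently of $L$.

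By Theorem \ref{t:3}(i), the indices with $\dist(y_i,\partial\Gamma)<\Lambda$ contribute at most $C\cH(E_\Lambda)$ in total. For any other index, use the coordinates of Theorem \ref{t:3}(ii) at $y_i$ and put $\zeta_i(x')=\omega_i(x',0)$. The matrix function
$$
\omega_i(x)A(\e x)-\zeta_i(x')A(\e y_i)
$$
has $C^2$ norm at most $C(L^{-1}+\e L)$ on $\{|x''|\leq3\}$, and it vanishes for $|x'|\geq L$. For small $\e$ we have $|x''|<2$ on $D\cap B(y_i,10L)$. So we may multiply this difference by a cutoff in $x''$ and estimate its contribution by Theorem \ref{t:3}(i). The term $\zeta_iA(\e y_i)$ is estimated by \eqref{A} and Theorem \ref{t:3}(ii). We obtain
$$
\int_D\omega_i\,S:A(\e x)\,dx\leq C(\eta+L^{-1}+\e L)\,\cH(B(y_i,10L)).
$$
Summing over $i$ and comparing with \eqref{low}, we find
$$
c_0\cH(D)+\frac{c_\Lambda}\e\,\cH(E_\Lambda)\leq C(\eta+L^{-1}+\e L)\,\cH(D)+C\cH(E_\Lambda).
$$
Choose $\eta$ small and then $L$ large, which fixes $\Lambda$. For small $\e$ the inequality forces $\cH(D)=0$. This contradicts $h>0$.
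\end{pf}

\begin{pf}[Proof of Theorem \ref{t:1} and Corollary \ref{c:1}.]
A compact connected curve or surface that is not contractible has nontrivial $\mathbb Z_2$-homology in degree $1$ or $2$. The same then holds for $\Omega_\e$, and \cite{BC} gives a solution.

If $M$ is contractible, it is an arc or a disc. In the setting of Theorem \ref{t:1} it then carries an expanding field, by Lemma \ref{l:exp}. By the same lemma, so does a surface as in Corollary \ref{c:1} that has no closed geodesic. In both cases Theorem \ref{t:2} applies.
\end{pf}

\section{Appendix}

We first prove Proposition \ref{p:tree}. We keep its notation and assume $f\not\equiv0$, so that $U>0$ in $\cC$. Put $W=GF\geq U$ and
$$
\mathcal R=\big([\zeta]+\|\zeta\|_\infty[\chi]\big)\cK(F).
$$

\medskip\noindent{\bf The random tree.}
We build a tree whose vertices $v$ have positions $x_v\in\cC$ and whose edges $b$ have lengths $t_b>0$. Start with an oriented root edge $(o,o')$. The triple $(x_o,x_{o'},t)$, where $t$ is the length of this edge, is distributed according to the finite measure
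$$
f(x)\,p_t(x,y)\,f(y)\,dx\,dy\,dt .
$$
From $o$ and $o'$, grow independent trees by the following rule. A vertex at $x$ is \emph{grounded} with probability $g(x)/f(x)$, and it then has no children. Otherwise it is \emph{free} and has five children. The position of each child and the length of the edge leading to it have the law $p_t(x,y)f(y)\,dy\,dt/U(x)$, independently for the five children. Let $\E$ denote integration with respect to the resulting finite measure.

Stop the construction after finitely many steps. Since $f-g=\chi^2U^5$, the density of the tree obtained is
\begin{equation}\label{dens}
\prod_{b=\{v,v'\}}p_{t_b}(x_v,x_{v'})\prod_{v\text{ free}}\chi(x_v)^2\prod_{v\text{ grounded}}g(x_v)\prod_{v\text{ not yet examined}}f(x_v).
\end{equation}
This expression does not refer to the root. So the measure is invariant under reversal of the root edge. On the event that $o$ is free, it is also invariant under moving the root to another of the six edges at $o$. Every oriented edge is reached from the root $b_0$ by such moves. This gives the mass transport principle \cite{AL,LP}:
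\begin{equation}\label{mtp}
\E\sum_b\mathfrak m(b_0,b)=\E\sum_b\mathfrak m(b,b_0).
\end{equation}
Here the sums run over oriented edges, and $\mathfrak m\geq0$ is any measurable function of the marked tree and of two of its oriented edges.

Regard each edge as a resistor of resistance $t_b$. Let $R_v$ be the effective resistance from $v$ to the grounded vertices and infinity, within the subtree of descendants of $v$. It is the increasing limit of numbers $R_v^{(n)}$, defined as follows. We set $R_v^{(n)}=0$ if $n=0$ or $v$ is grounded. Otherwise
$$
\frac1{R_v^{(n)}}=\sum_{i=1}^5\frac1{t_i+R_{v_i}^{(n-1)}},
$$
where the $v_i$ are the children of $v$ and the $t_i$ are the corresponding lengths. Let $\bar R(y)$ be the mean of $R_v$ given $x_v=y$, and set
$$
V(x)=\iint p_t(x,y)f(y)\big(t+\bar R(y)\big)\,dy\,dt .
$$

\begin{lem}\label{l:R}
We have $\int FV\leq C\cK(F)$. In particular, all the $R_v$ are finite almost everywhere.
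\end{lem}

\begin{pf}
Define $\bar R_n$ and $V_n$ in the same way from $R^{(n)}$. The harmonic mean is at most the arithmetic mean, so for a free vertex
$$
R_v^{(n)}\leq\frac1{25}\sum_{i=1}^5\big(t_i+R_{v_i}^{(n-1)}\big).
$$
Taking means gives $f\bar R_n\leq\frac15\chi^2U^4V_{n-1}$. Since $\int_0^\infty tp_t\,dt$ is the kernel of $G^2$, we have $V_n=GU+G(f\bar R_n)$. Using $U\leq W$ and $\chi^2W^5\leq F$, we get
$$
\int FV_n\leq\int WU+\frac15\int\chi^2WU^4V_{n-1}\leq\int W^2+\frac15\int FV_{n-1}.
$$
Also $\int FV_0\leq\int W^2$. Hence $\int FV\leq\frac54\int W^2$, and $\int W^2\leq C\cK(F)$ by \eqref{ker}.
\end{pf}

We recall some standard facts on electrical networks \cite{LP}. For a function $\xi$ on the vertices, let
$$
\cE(\xi)=\sum_{b=\{v,v'\}}\frac{(\xi(v)-\xi(v'))^2}{t_b}.
$$
Let $\cG$ be the Green function of the network grounded at the grounded vertices and at infinity. It is the reproducing kernel of the completion, for $\cE$, of the finitely supported functions that vanish at grounded vertices. We have $\cG(o,o)\leq t+R_{o'}$.

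For an oriented edge $b=(v_1,v_2)$, put $\xi^b=(\cG(\cdot,v_1)-\cG(\cdot,v_2))/t_b$. For a free vertex $v$, the number $\xi^b(v)$ is the current through $b$ when a unit current enters at $v$. Therefore
\begin{equation}\label{kir}
\sum_{b\text{ starting at }v}\xi^b(v)=1,\qquad\sum_{b\text{ oriented}}t_b\,\xi^b(v)^2=2\cG(v,v).
\end{equation}
For the root edge we write $\xi=\xi^{b_0}$. Then $\xi(o)=\beta$ and $\xi(o')=-\beta'$, where
$$
\beta=\frac{R_o}{R_o+t+R_{o'}},\qquad\beta'=\frac{R_{o'}}{R_o+t+R_{o'}} .
$$
The reproducing property gives
\begin{equation}\label{en}
t\,\cE(\xi)=\beta+\beta' .
\end{equation}

On $\{\chi>0\}$, let $\kappa=-\partial_e^2\log\chi^2$. Since $0\leq\chi\leq1$, we have $|\nabla\chi|^2\leq2\|D^2\chi\|_\infty$, and so $\chi^2|\kappa|\leq C[\chi]$.

\begin{lem}\label{l:mt}
We have
$$
\E[\zeta(x_o)\beta]=\E[\zeta(x_{o'})\beta']=\frac16\int\zeta\chi^2U^6,\qquad
\E\Big[t\sum_{v\text{ free}}\xi(v)^2\kappa_+(x_v)\Big]\leq C[\chi]\,\cK(F).
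$$
\end{lem}

\begin{pf}
If $o$ is grounded, then $\beta=0$. If $o$ is free, the six edges at $o$ are exchangeable, and by \eqref{kir} their currents add up to $1$. Hence
$$
\E[\zeta(x_o)\beta]=\tfrac16\E[\zeta(x_o)1_{o\text{ free}}]=\tfrac16\int\zeta\chi^2U^6 .
$$
Reversing the root gives the identity for $\beta'$.

For the last bound, apply \eqref{mtp} to $\mathfrak m(b,\tilde b)=t_b\,\xi^b(v)^2\kappa_+(x_v)1_{v\text{ free}}$, where $v$ is the initial vertex of $\tilde b$. By \eqref{kir},
$$
6\,\E\Big[t\sum_{v\text{ free}}\xi(v)^2\kappa_+(x_v)\Big]=2\,\E\big[\cG(o,o)\kappa_+(x_o)1_{o\text{ free}}\big]\leq2\int\kappa_+\chi^2U^5V .
$$
Since $U^5\leq F$ where $\chi\neq0$, Lemma \ref{l:R} completes the proof.
\end{pf}

From now on, $s=(x_o-x_{o'})\cdot e$.

\begin{lem}\label{l:cr}
We have $\displaystyle\E\Big[\zeta(x_o)\frac{s^2}{2t}\Big]\geq\frac13\int\zeta\chi^2U^6-C\mathcal R$.
\end{lem}

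\begin{pf}
Let $\cN$ be the network alone: the shape of the tree, the set of grounded vertices and the lengths. The quantities $t,\beta,\beta',\xi$ depend only on $\cN$.

For $n\geq1$, let $\xi_n$ agree with $\xi$ at $o$ and $o'$. Let it vanish at grounded vertices and from generation $n$ on, and be harmonic at the remaining vertices. Since $R^{(n)}_v$ increases to $R_v$, we have $|\xi_n|\leq|\xi|$ and $\cE(\xi_n)\to\cE(\xi)$.

Condition on $\cN$ and on all coordinates of the positions, except the finitely many numbers $x_v\cdot e$ with $\xi_n(v)\neq0$. By \eqref{dens}, these numbers have a density proportional to
$$
\Phi=\prod_{\xi_n(v)\neq0}\chi(x_v)^2\ \prod_{b=\{v,v'\}}\exp\Big(-\frac{((x_v-x_{v'})\cdot e)^2}{4t_b}\Big),
$$
where the second product runs over the edges that meet the support of $\xi_n$. The function $\Phi$ is the square of a smooth nonnegative function with compact support. This justifies the integrations by parts below.

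Let $\partial$ be the derivative that moves each $x_v$ with velocity $\xi_n(v)e$, and put $Z=-\partial\log\Phi$. Then
$$
\partial s=\beta+\beta',\qquad\partial Z=\tfrac12\cE(\xi_n)+\sum_v\xi_n(v)^2\kappa(x_v).
$$
In the next formulas $\zeta$ and its derivatives are evaluated at $x_o$. Integration by parts gives
\begin{align*}
\E[\zeta sZ\mid\cN]&=\E[\zeta(\beta+\beta')+\beta s\,\partial_e\zeta\mid\cN],\\
\E[\zeta Z^2\mid\cN]&=\E[\zeta\,\partial Z+\beta^2\partial_e^2\zeta\mid\cN].
\end{align*}
We insert these in the inequality $s^2/(2t)\geq2sZ-2tZ^2$, and we use $0\leq\beta\leq1$ and $|\xi_n|\leq|\xi|$. This yields
\begin{align*}
\E\Big[\zeta\frac{s^2}{2t}\,\Big|\,\cN\Big]\geq{}&\big(2(\beta+\beta')-t\,\cE(\xi_n)\big)\,\E[\zeta\mid\cN]\\
&-2\,\E\Big[[\zeta](|s|+t)+\|\zeta\|_\infty\,t\sum_{v\text{ free}}\xi(v)^2\kappa_+(x_v)\,\Big|\,\cN\Big].
\end{align*}
Let $n\to\infty$. By \eqref{en}, the first factor tends to $\beta+\beta'$. Now integrate over $\cN$. By \eqref{ker}, $\E[t+|x_o-x_{o'}|]\leq C\cK(F)$. This controls the term with $|s|+t$. It also allows us to replace $\zeta(x_o)\beta'$ by $\zeta(x_{o'})\beta'$, at a cost $C\mathcal R$. Lemma \ref{l:mt} then gives the result.
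\end{pf}

\begin{lem}\label{l:br}
We have $\displaystyle\Big|\int\zeta(\partial_eU)^2-\E\Big[\zeta(x_o)\Big(\frac12-\frac{s^2}{4t}\Big)\Big]\Big|\leq C\mathcal R$.
\end{lem}

\begin{pf}
Write each factor $\partial_eU$ as a time integral of the heat kernel, with times $\sigma$ and $t-\sigma$. The integration in the last $3-j$ variables is done by the semigroup property of $q_t$. We obtain
$$
\int\zeta(\partial_eU)^2=\E[J(x_o',x_{o'}',t)],\qquad
J(x',y',t)=\int_0^t\Big\langle\zeta(z)\frac{((z-x')\cdot e)((z-y')\cdot e)}{4\sigma(t-\sigma)}\Big\rangle d\sigma .
$$
Here $\langle\cdot\rangle$ is the average over a Gaussian point $z\in\R^j$ with mean $x'+\frac\sigma t(y'-x')$ and covariance $\frac{2\sigma(t-\sigma)}tI$.

Expand $\zeta$ at the midpoint $\bar x=(x'+y')/2$. The constant term contributes
$$
\zeta(\bar x)\Big(\frac12-\frac{((x'-y')\cdot e)^2}{4t}\Big).
$$
The linear term contributes $0$, because it is odd under $(z,\sigma)\mapsto(2\bar x-z,t-\sigma)$.

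For the remainder, put $N=(1+|x'-y'|^2/t)^{1/2}$. The $L^4$ norms of $z-x'$, $z-y'$ and $z-\bar x$ are at most $CN\sqrt\sigma$, $CN\sqrt{t-\sigma}$ and $CN\sqrt t$ respectively. So the remainder is at most
$$
C[\zeta]\,tN^4\int_0^t\frac{d\sigma}{\sqrt{\sigma(t-\sigma)}}\leq C[\zeta]\,tN^4 .
$$
Replacing $\zeta(\bar x)$ by $\zeta(x')$ costs at most $C[\zeta]|x'-y'|N^2$. By \eqref{ker}, both errors integrate to at most $C[\zeta]\cK(F)$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{p:tree}.]
We have $\E[\zeta(x_o)]=\int\zeta fU$ and $\chi^2U^6=fU-gU$. Lemmas \ref{l:cr} and \ref{l:br} give
$$
\int\zeta(\partial_eU)^2\leq\frac12\int\zeta fU-\frac16\int\zeta\chi^2U^6+C\mathcal R=\frac13\int\zeta fU+\frac16\int\zeta gU+C\mathcal R .
$$
\end{pf}

It remains to construct the vector fields used in Section 4.

\begin{lem}\label{l:exp}
$M$ carries an expanding field in each of the following cases:
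\begin{itemize}
\item[\rm(a)] $M$ is an arc;
\item[\rm(b)] $M$ is a disc of nonpositive Gauss curvature, with arbitrary smooth boundary;
\item[\rm(c)] $M$ is an orientable surface with nonempty strictly convex boundary and no closed geodesic.
\end{itemize}
\end{lem}

\begin{pf}
(a) Take $X=s\,\partial_s$, where $s$ is arc length measured from an interior point.

(b) We use two theorems of Alexander, Berg and Bishop. First, a simply connected compact surface with boundary and nonpositive curvature is CAT$(0)$ for its intrinsic distance \cite{ABB2}. In dimension two no condition on the boundary is needed. Second, the shortest paths of a compact manifold with boundary are $C^1$, with uniformly bounded acceleration \cite{ABB1}.

Fix an interior point $y_0$. Let $X_0(y)$ be the final velocity of the shortest path $[0,1]\to M$ from $y_0$ to $y$, parametrized with constant speed. These paths are unique and form a compact set in $C^1$, so $X_0$ is continuous on $M$. They arrive from within $M$, so $X_0\cdot\mathbf n\geq0$ on $\partial M$, where $\mathbf n$ is the outer conormal.

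In the interior, $X_0$ is the gradient of $\phi=\frac12\dist_M(y_0,\cdot)^2$. The CAT$(0)$ inequality gives $\nabla^2\phi\geq I$ in the sense of distributions. In a chart, this says that the matrix $\partial_i(X_0)_l+\partial_l(X_0)_i$ of derivatives of the covariant components is bounded below by a continuous matrix function. Such an inequality survives mollification, up to an error that tends to $0$ uniformly.

We mollify in each chart, after a small inward translation in the boundary charts, and glue with a partition of unity. This produces smooth fields $X_n\to X_0$, uniformly on $M$, with
$$
\langle\nabla_\tau X_n,\tau\rangle\geq(1-o(1))|\tau|^2 .
$$
Let $\tilde{\mathbf n}$ be a smooth extension of $\mathbf n$ to $M$. Fix $\sigma>0$ with $\sigma\|\nabla\tilde{\mathbf n}\|_\infty\leq1/2$. Then $X_n+\sigma\tilde{\mathbf n}$ is expanding for large $n$.

(c) By a theorem of Betel\'u, Gulliver and Littman \cite{BGL}, in the form stated in \cite[Lemma 2.2]{PSUZ}, such a surface admits a smooth function $\phi$ with $\nabla^2\phi>0$. By convexity of the boundary, there is $\varrho_0>0$ such that $\varrho$ is smooth and $\nabla^2\varrho\leq0$ on $\{\varrho\leq2\varrho_0\}$. Let $\psi$ be smooth, convex and nonincreasing, with $\psi'(0)<0$ and $\psi=0$ on $[\varrho_0,\infty)$. Then $\psi(\varrho)$ is convex, and $\nabla(\phi+K\psi(\varrho))$ is expanding for large $K$.
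\end{pf}

\end{document}
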